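\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\presn}[2]{\langle #1\mid #2\rangle}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\defn}[1]{\textit{\textbf{#1}}}

\title{Composition factors of finite groups of deficiency zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A finite group has deficiency zero if it can be presented with as many
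  relations as generators. Johnson and Robertson asked which non-abelian
  simple groups are composition factors of such groups. We prove that all of
  them are. More precisely, for every finite group $K$ we construct a finite
  group $G$ with $2$ generators and $2$ relations such that $K$ is a quotient
  of a subnormal subgroup of $G$, and $G$ has the same non-abelian composition
  factors as $K$. One of the two relations does not depend on $K$. The proof
  uses neither the classification of finite simple groups nor machine
  computation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section-intro}

A group with fewer defining relations than generators has infinite
abelianisation. The best that can be hoped for in a finite group is therefore a
presentation with equally many generators and relations, and a finite group with
such a presentation is said to have \defn{deficiency zero}. These groups have
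trivial Schur multiplier, and examples have been hard to find. Early ones are
due to Neumann~\cite{Neumann} and Mennicke~\cite{Mennicke}; accounts of later
work can be found in~\cite{JR,HNO,HHKR}. In the eighth issue of the Kourovka
Notebook, Johnson and Robertson asked which non-abelian simple groups can occur
as composition factors of finite groups of deficiency
zero~\cite[Problem 8.12(d)]{Kourovka}. The purpose of this paper is to answer
their question.

The groups $\PSL(2,p)$ occur, by the following theorem.

\begin{theorem}[Campbell and Robertson~\cite{CR}, 1980]\label{theorem-CR}
  If $p$ is an odd prime, then $\SL(2,p)$ is defined by the presentation
  \[
    \presn{x,y}{x^2=(xy)^3,\quad
    (xy^4xy^{(p+1)/2})^2y^px^{2\lfloor p/3\rfloor}=1}.
  \]
\end{theorem}

We know of no other infinite family of simple groups that has been shown in the
literature to occur. Individual groups have been treated by computer, notably in
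the work of Campbell, Havas, Ramsay, and Robertson~\cite{CHRR1,CHRR2} on the
simple groups of order less than a million and their covers. Guralnick, Kantor,
Kassabov, and Lubotzky~\cite{GKKL1,GKKL2} proved that the non-abelian finite
simple groups, except possibly the Ree groups ${}^2G_2(q)$, have presentations
with boundedly many relations. They also came within one relation of a second
infinite family.

\begin{theorem}[Guralnick, Kantor, Kassabov, and Lubotzky~\cite{GKKL2},
  2011]\label{theorem-GKKL}
  If $p\equiv 11\pmod{12}$ is prime and $T$ is the subgroup of index $2$ in
  $\operatorname{AGL}(1,p)$, then $A_{p+2}\times T$ has a presentation with $2$
  generators and $3$ relations.
\end{theorem}

Wilson~\cite{Wilson} has conjectured that the universal cover of every
non-abelian finite simple group can be presented with $2$ generators and $2$
relations. We do not prove that conjecture, but we show that it predicts the
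correct answer to the question of Johnson and Robertson. Our main result is as
follows.

\begin{theorem}[\textbf{Two generators and two relations}]\label{theorem-main}
  For every finite group $K$ there is a word $W$ in $x^{\pm1}$ and $y^{\pm1}$
  such that the group
  \[
    G=\presn{x,y}{y^2x^{-1}y^2=x^3,\quad W=1}
  \]
  has the following properties:
  \begin{enumerate}[\rm (a)]
    \item $G$ is finite;
    \item $K$ is a quotient of a subnormal subgroup of $G$;
    \item a non-abelian simple group is a composition factor of $G$ if and only
      if it is a composition factor of $K$.
  \end{enumerate}
\end{theorem}

Neither the number of generators nor the number of relations can be reduced,
unless $K$ is cyclic. Taking $K$ to be a direct product of simple groups gives
the answer to Johnson and Robertson's question.

\begin{corollary}[\textbf{Composition factors}]\label{corollary-main}
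  Every finite simple group is a composition factor of a finite group of
  deficiency zero. Furthermore, every finite set of non-abelian finite simple
  groups is the set of non-abelian composition factors of such a group.
\end{corollary}

Our method comes from the work of Aird, Mitchell, and Whyte~\cite{AMW} on
transformation monoids. They save relations by disturbing one side of a
commutation relation so that it carries a second relation. For example, in the
symmetric inverse monoid they replace $\gamma\eta=\eta\gamma$ and $\eta^2=\eta$,
where $\gamma=(2,3,\ldots,n)$, by
\[
  \gamma\eta=\eta^2\gamma.
\]
The conjugates of the disturbed relation still force $\gamma$ and $\eta$ to
commute, and after that the second relation can be read off. We disturb
\emph{both} factors, replacing $\alpha\beta=\beta\alpha$ by
\[
  \alpha\beta=\beta'\alpha'.
\]
Under suitable hypotheses this still forces two subgroups to commute
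(Lemma~\ref{lemma-disturbed}), and it then yields two further relations, modulo
central elements, one in each subgroup. If the two subgroups are conjugate, then
both of these relations apply to the same group. Either of them can be another
disturbed commutation relation, and so the saving can be repeated.

Two older ideas also play a part. The use of an affine group to spread one
relation over many pairs of generators is taken from~\cite[Section 3.1]{GKKL2}.
The device of equating two relators so that both become central is the one behind
Theorem~\ref{theorem-CR}.

The paper has the following structure. Section~\ref{section-prelims} contains
notation and three short lemmas. In Section~\ref{section-H} we pack arbitrarily
many relations into one, and obtain a finite group with $2$ generators and $4$
relations that involves a prescribed group. In Sections~\ref{section-Q}
and~\ref{section-G} we lower the number of relations to $3$ and then to $2$, each
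time passing to a group that resembles a wreath product with $C_2$. The proof of
Theorem~\ref{theorem-main} is completed in Section~\ref{subsection-main}.

Every group that we construct has a subgroup of index $2$, and the simple groups
lie well below the top of it. This leaves the following question, which is
intermediate between Corollary~\ref{corollary-main} and Wilson's conjecture.

\begin{openproblem}
  Is every finite simple group a quotient of a finite group of deficiency zero?
\end{openproblem}

\section{Preliminaries}\label{section-prelims}

Permutations act on the right. If $g$ and $h$ are elements of a group, then
$g^h=h^{-1}gh$; an exponent that is an integer or a residue class denotes a
power. Two subgroups \defn{commute} if every element of one commutes with every
element of the other. The \defn{exponent sum} of a word is the sum of the
exponents of all of its letters. Except where we say otherwise, notation
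introduced in one of Sections~\ref{section-H}, \ref{section-Q},
and~\ref{section-G} is local to that section.

If $\Gamma$ is a finite group, then $\cf(\Gamma)$ denotes the set of isomorphism
types of its non-abelian composition factors. By the Jordan--H\"older theorem, if
$M$ and $M'$ are normal subgroups of $\Gamma$, then
\[
  \cf(\Gamma)=\cf(M)\cup\cf(\Gamma/M),\qquad
  \cf\bigl(\Gamma/(M\cap M')\bigr)=\cf(\Gamma/M)\cup\cf(\Gamma/M').
\]

We write $\Gamma\wr C_2=(\Gamma\times\Gamma)\rtimes\gen{\sigma}$, where the
involution $\sigma$ exchanges the coordinates. For $\gamma\in\Gamma$, the element
$\sigma_\gamma=\sigma\cdot(\gamma,1)$ satisfies
\begin{equation}\label{eq-wreath}
  \sigma_\gamma^2=(\gamma,\gamma),\qquad
  (g,h)^{\sigma_\gamma}=(h^\gamma,g)\quad\text{for all }g,h\in\Gamma.
\end{equation}

The next lemma is used at each of the three stages of the construction.

\begin{lemma}\label{lemma-disturbed}
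  Let $b$ and $c$ be commuting elements of a group. Suppose that $\alpha$ and
  $\alpha'$ commute with $b$, that $\beta$ and $\beta'$ commute with $c$, and
  that $\alpha\beta=\beta'\alpha'$. Then the subgroups $\gen{c,c^\alpha}$ and
  $\gen{b,b^{\beta^{-1}}}$ commute.
\end{lemma}
\begin{proof}
  The element $c^{\alpha\beta}=c^{\beta'\alpha'}=c^{\alpha'}$ commutes with
  $b^{\alpha'}=b$, and so $c^\alpha$ commutes with $b^{\beta^{-1}}$. Also,
  $c^\alpha$ commutes with $b^\alpha=b$, and $b^{\beta^{-1}}$ commutes with
  $c^{\beta^{-1}}=c$.
\end{proof}

Schur's theorem states that if the centre of a group has finite index, then its
derived subgroup is finite~\cite[10.1.4]{Robinson}. We apply it in the following
form.

\begin{lemma}[Schur]\label{lemma-schur}
  A group with finite abelianisation whose centre has finite index is finite.
\end{lemma}

Finally, we reduce to groups generated by involutions.

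\begin{lemma}\label{lemma-involutions}
  For every finite group $K$ there is a finite group $P$ generated by
  involutions such that a subgroup of index $2$ in $P$ maps onto $K$, and
  $\cf(P)=\cf(K)$.
\end{lemma}
\begin{proof}
  Let $P\leq K\wr C_2$ be generated by the involutions $(g,g^{-1})\sigma$ with
  $g\in K$. The subgroup $P\cap(K\times K)$ has index $2$ and contains every
  $(g,g^{-1})$. It therefore projects onto both coordinates, and the kernels of
  the two projections intersect trivially.
\end{proof}

\section{A presentation with $4$ relations}\label{section-H}

The first stage of the construction is the following theorem.

\begin{theorem}\label{theorem-H}
  Let $P$ be a non-trivial finite group generated by involutions. Then there are
  an integer $n\geq2$ and a word $\rho$ in two letters, with exponent sum at
  least $2$, for which the following holds. If $N=17^n$ and
  $m=16\cdot17^{n-1}$, then the group $H$ with generators $a,f$ and relations
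  \begin{enumerate}[label=\rm (H\arabic*), ref=\rm H\arabic*]
    \item\label{rel-H1} $a^N=1$;
    \item\label{rel-H2} $f^m=1$;
    \item\label{rel-H3} $a^{f^2}=a^2$;
    \item\label{rel-H4} $\rho(a,a^f)=1$
  \end{enumerate}
  is finite, has a normal subgroup that maps onto $P$, and satisfies
  $\cf(H)\subseteq\cf(P)$.
\end{theorem}

\subsection{The first three relations}\label{subsection-H0}

For the moment $n\geq2$ is arbitrary. We set
\[
  p=17,\qquad \Omega=\Z/N\Z,\qquad t=p^{n-1}.
\]
The units of $\Omega$ form a cyclic group of order $m$, and a unit is a square if
and only if it is congruent modulo $17$ to one of $\pm1,\pm2,\pm4,\pm8$. Since
$2$ has order $8$ modulo $17$ and $2^8\not\equiv1\pmod{17^2}$, the unit $2$ has
order $m/2$. Hence it generates the group of squares, and
\begin{equation}\label{eq-minus-one}
  2^{m/4}\equiv-1\pmod N.
\end{equation}
We fix $\lambda\in\Omega$ with $\lambda^2=2$. This unit is not a square, since
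the order of $2$ does not divide $m/4$.

Let $\Aff(\Omega)$ be the group of permutations $i\mapsto\mu i+\mu'$ of $\Omega$
with $\mu$ a unit, and let $T$ be the subgroup of those for which $\mu$ is a
square. We write $i\sim j$ if $j-i$ is a square unit. This relation is symmetric,
and $T$ is transitive on the ordered pairs $(i,j)$ with $i\sim j$.

Let $H_0$ be the group defined by~\ref{rel-H1}, \ref{rel-H2}, and~\ref{rel-H3}.
There is a homomorphism $T\to H_0$ sending $i\mapsto i+1$ to $a$ and
$i\mapsto2i$ to $f^2$, and we denote elements of $T$ and their images by the same
symbols. Let $\bar a$ be the element of $\gen{a^f}$ with $\bar a^\lambda=a^f$.
Then $\bar a^f=a^\lambda$ and $\bar a^{f^2}=\bar a^2$. For $i,j\in\Omega$ we
define
\[
  d(i,j)=a^{-i}\,\bar a^{\,i-j}\,a^j.
\]
Direct substitution shows that, for all $i,j,l\in\Omega$ and $\tau\in T$,
\begin{equation}\label{eq-d}
  d(i,j)\,d(j,l)=d(i,l),\qquad
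  d(i,j)^\tau=d(i\tau,j\tau),\qquad
  d(i,j)^f=d(0,\lambda i)\,d(\lambda j,0).
\end{equation}
Thus the subgroup $B\leq\gen{a,a^f}$ generated by all of the $d(i,j)$ is normal
in $H_0$. Since $d(1,0)=a^{-1}\bar a$, the quotient $H_0/B$ is a finite
metacyclic group.

For $i\in\Omega$ and $0\leq\ell\leq n-2$ we set
\[
  B_i=\gen{d(j,j')\mid j\equiv j'\equiv i\ (\mathrm{mod}\ t)},\qquad
  C_\ell(i)=\gen{B_j\mid j\equiv i\ (\mathrm{mod}\ p^{\ell+1})}.
\]
By~\eqref{eq-d}, $B_i$ is generated by the elements $d(i,i+st)$ with $s\in\Z$.
Also, $B_i^\tau=B_{i\tau}$ and $C_\ell(i)^\tau=C_\ell(i\tau)$ for $\tau\in T$.
Since $d(i,j)^f=d(\lambda j,\lambda i)^{d(\lambda i,0)}$, we have
\begin{equation}\label{eq-Bf}
  B_i^f=B_{\lambda i}^{\,d(\lambda i,0)}.
\end{equation}

Let $e=a^t$, and for $0\leq\ell\leq n-2$ define $b_\ell,c_\ell\in T$ by
\[
  b_\ell\colon i\mapsto i+p^{n-1-\ell}\,i,\qquad
  c_\ell\colon i\mapsto i+p^{n-1-\ell}(i-p^\ell).
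\]

\begin{lemma}\label{lemma-bc}
  The elements $b_\ell$ and $c_\ell$ commute. The element $b_\ell$ centralises
  $C_\ell(0)$ and acts on $C_\ell(p^\ell)$ as $e$ does. The element $c_\ell$
  centralises $C_\ell(p^\ell)$ and acts on $C_\ell(0)$ as $e^{-1}$ does.
\end{lemma}
\begin{proof}
  We have $c_\ell=b_\ell e^{-1}$, and $b_\ell$ commutes with $e$ because it
  fixes $t$. The map $b_\ell$ fixes every $i\equiv0\pmod{p^{\ell+1}}$ and adds
  $t$ to every $i\equiv p^\ell\pmod{p^{\ell+1}}$. The rest follows
  from~\eqref{eq-d}.
\end{proof}

\subsection{The fourth relation}\label{subsection-H4}

We first replace $P$ by a group with more symmetry. Choose $\nu\geq1$ such that
$P$ is generated by at most $p^{\nu-1}$ involutions, and let
$\Delta=\Z/p^\nu\Z$. A \defn{line} is a coset of $p^{\nu-1}\Delta$; every line has
$17$ points. Let $F$ be the free product of groups $\gen{z_\delta}$ of order $2$,
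for $\delta\in\Delta$. Assign to each generating involution of $P$ a line of its
own, and two points on that line. We define a surjection $\pi\colon F\to P$ by
sending $z_\delta$ to the corresponding involution if $\delta$ is one of these
points, and to $1$ otherwise.

The group $\Aff(\Delta)$ acts on $F$ by permuting the generators. Let $U$ be the
quotient of $F$ by the intersection of the images of $\ker\pi$ under this action.
Then $U$ is finite, $U$ maps onto $P$, $\cf(U)=\cf(P)$, and $\Aff(\Delta)$ acts
on $U$.

The product of the $17$ generators on a line, taken in any order, belongs to
$\ker\pi$. Affine maps permute the lines, and so this product is trivial in $U$.
Hence each $z_\delta$ equals, in $U$, the product of the other $16$ generators on
its line. In particular, $U$ is generated by the elements $z_\delta z_{\delta'}$
with $\delta$ and $\delta'$ on a common line. We fix a finite presentation for
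$U$ on these generators, with $k\geq1$ relators, and from now on we take
\[
  n=k+1+\nu.
\]
The elements $d(p^{k+1}\delta,p^{k+1}\delta')$, with $\delta$ and $\delta'$ on a
common line, generate $C_k(0)$. Substituting them for the $z_\delta z_{\delta'}$
turns the relators of $U$ into elements $r_1,\ldots,r_k\in C_k(0)$.

Next, we define
\[
  \xi=d(t,2t)\,d(3t,4t)\cdots d(15t,16t)\in B_0.
\]
For $1\leq\ell\leq k$, let $\eta_\ell$ and $\bar r_\ell$ be the conjugates of
$\xi$ and $r_\ell$ by $a^{p^\ell}$. Both belong to $C_\ell(p^\ell)$. We set
\begin{equation}\label{eq-rho}
  \rho_{k+1}=1,\qquad
  \rho_\ell=\bar r_\ell\cdot\eta_\ell^{-1}\xi\eta_\ell\xi^{-1}\cdot\rho_{\ell+1}
  \quad(\ell=k,k-1,\ldots,1).
\end{equation}
By downward induction, $\rho_{\ell+1}\in C_\ell(0)$ for $0\leq\ell\leq k$. Let
$\omega\in T$ be the involution $i\mapsto1-i$. The fourth relation is
\begin{equation}\label{eq-fourth}
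  d(0,1)=\beta\alpha,\qquad\text{where}\quad
  \beta=\xi^\omega\in B_1\quad\text{and}\quad\alpha=\rho_1\xi^{-1}\in C_0(0).
\end{equation}
Both sides belong to $\gen{a,a^f}$, and so~\eqref{eq-fourth} can be written in
the form~\ref{rel-H4}. By~\ref{rel-H1} we may multiply $\rho$ by $N$th powers of
its first letter, and so we may assume that its exponent sum is at least $2$.

This defines $H$. For the rest of the section we work in $H$, keeping the same
names for the images of elements and subgroups of $H_0$.

\begin{lemma}\label{lemma-H-onto}
  The normal subgroup $B$ of $H$ maps onto $P$.
\end{lemma}
\begin{proof}
  Let $\bar U$ be the direct product of $p^{k+1}$ copies of $U$, one for each
  residue class modulo $p^{k+1}$ in $\Omega$. We identify $\Delta$ with the class
  of $i$ by $\delta\mapsto i+p^{k+1}\delta$, so that $\bar U$ has generators
  $z_i$ indexed by $\Omega$. Because $\Aff(\Delta)$ acts on $U$, the choice of
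  representatives is immaterial, and $\Aff(\Omega)$ acts on $\bar U$ by
  $z_i^\tau=z_{i\tau}$.

  Let $\hat\lambda\in\Aff(\Omega)$ be multiplication by $\lambda$; it commutes
  with $z_0$. Sending $a$ to $i\mapsto i+1$ and $f$ to $\hat\lambda z_0$ defines
  a homomorphism $H_0\to\bar U\rtimes\Aff(\Omega)$. It sends $\bar a$ to
  $a^{z_0}$, and hence $d(i,j)$ to $z_iz_j$. Consequently $r_\ell\mapsto1$,
  $\xi\mapsto z_0$, and $\eta_\ell\mapsto z_{p^\ell}$. Since $z_0$ commutes with
  $z_{p^\ell}$ for $\ell\leq k$, every $\rho_\ell$ is sent to $1$. The
  relation~\eqref{eq-fourth} becomes $z_0z_1=z_1z_0$, which holds. So the
  homomorphism factors through $H$, and it maps $B$ onto $\bar U$.
\end{proof}

\subsection{Recovering the commutation relations}\label{subsection-H-commute}

Conjugating~\eqref{eq-fourth} by the elements of $T$ shows that
\begin{equation}\label{eq-d-in}
  d(i,j)\in B_j\,C_0(i)\qquad\text{whenever }i\sim j.
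\end{equation}
The elements $d(i,i+1)$ generate $B$, and so $B$ is generated by the subgroups
$B_i$.

\begin{lemma}\label{lemma-top}
  If $i\not\equiv j\pmod p$, then $B_i$ and $B_j$ commute. Furthermore,
  \begin{equation}\label{eq-differences}
    B_0=\gen{\xi^{e^s}\xi^{-1}\mid s\in\Z}=\gen{\xi^{-1}\xi^{e^s}\mid s\in\Z}.
  \end{equation}
\end{lemma}
\begin{proof}
  \textbf{Step 1.} We show that
  \begin{equation}\label{eq-square}
    \text{if } i\sim j,\text{ then } B_j^{\,d(j,i)}\leq B_j
    \text{ and } B_j^{\,d(j,i)}\text{ commutes with }B_i.
  \end{equation}
  It suffices to treat $(i,j)=(0,1)$. Write $\beta_s=\beta^{e^s}\in B_1$ and
  $\alpha_q=\alpha^{e^q}$. By Lemma~\ref{lemma-bc},
  conjugating~\eqref{eq-fourth} by $b_0^sc_0^{-q}$ gives
  $d(qt,1+st)=\beta_s\alpha_q$ for all $q,s\in\Z$. Therefore
  \[
    d(qt,0)=d(qt,1+st)\,d(0,1+st)^{-1}=\beta_s\,\alpha_q\alpha^{-1}\beta_s^{-1}.
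  \]
  The left side does not depend on $s$. Comparing with $s=0$, we see that
  $\beta_s\beta^{-1}$ commutes with every $d(qt,0)$, and hence with $B_0$. On the
  other hand, $d(1,1+st)=d(0,1)^{-1}d(0,1+st)=\alpha^{-1}\beta^{-1}\beta_s\alpha$,
  and the conjugate of this element by $d(1,0)=\alpha^{-1}\beta^{-1}$ is
  $\beta_s\beta^{-1}$. So
  \[
    B':=B_1^{\,d(1,0)}=\gen{\beta_s\beta^{-1}\mid s\in\Z}\leq B_1,
  \]
  and~\eqref{eq-square} follows.

  \textbf{Step 2.} We show that
  \begin{equation}\label{eq-nonsquare}
    \text{if } j-i\text{ is a non-square unit, then } B_j^{\,d(i,j)}\leq B_j
    \text{ and } B_j\text{ commutes with }B_i.
  \end{equation}
  Every such pair is of the form $(\lambda i,\lambda j)$ with $i\sim j$.
  By~\eqref{eq-d} and~\eqref{eq-Bf}, conjugation by $f$ sends $B_j^{\,d(j,i)}$ to
  $B_{\lambda j}^{\,d(\lambda i,0)}$. By~\eqref{eq-square}, this subgroup is
  contained in $B_{\lambda j}^{\,d(\lambda j,0)}$ and commutes with
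  $B_{\lambda i}^{\,d(\lambda i,0)}$. Conjugating the first of these statements
  by $d(0,\lambda j)$, and the second by $d(0,\lambda i)$,
  gives~\eqref{eq-nonsquare}.

  \textbf{Step 3.} We show that $B'=B_1$. Since $-3$ is not a square modulo $17$,
  Step 2 implies that $B_1^{\,d(4,1)}\leq B_1$ and that $C_0(4)$ centralises
  $B_1$. As $d(4,0)=d(4,1)\,d(1,0)$, it follows that $B_1^{\,d(4,0)}\leq B'$. But
  $4\sim0$, and so $d(4,0)\in B_0\,C_0(4)$ by~\eqref{eq-d-in}. Both $B_0$ and
  $C_0(4)$ centralise $B'$, and hence so does $d(4,0)$. Thus $B_1\leq B'$, as
  claimed.

  Now Step 1 shows that $B_0$ and $B_1$ commute, so that $B_i$ and $B_j$ commute
  whenever $i\sim j$. Step 2 covers the other pairs with $i\not\equiv j\pmod p$.
  Conjugating $B_1=\gen{\beta_s\beta^{-1}\mid s\in\Z}$ by $\omega$, which inverts
  $e$, gives the first equality in~\eqref{eq-differences}. The second follows by
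  conjugating by $\xi\in B_0$.
\end{proof}

\begin{lemma}\label{lemma-lambda}
  If $j\equiv0\pmod p$, then the subgroups $[B_0,B_j]$ and $[B_0,B_{\lambda j}]$
  are conjugate in $H$.
\end{lemma}
\begin{proof}
  We have $1\sim0$ and $1\sim\lambda j$. By~\eqref{eq-d-in},
  \[
    d(\lambda j,0)=d(1,\lambda j)^{-1}d(1,0)\in C_0(1)\,B_{\lambda j}\,B_0\,C_0(1).
  \]
  Since $C_0(1)$ commutes with $C_0(0)$, equation~\eqref{eq-Bf} shows that
  $B_j^f=B_{\lambda j}^{\gamma}$ for some $\gamma\in B_0$. It also shows that
  $B_0^f=B_0$. Hence $f\gamma^{-1}$ conjugates the first subgroup to the second.
\end{proof}

Let $1=Z_0\leq Z_1\leq\cdots$ be the upper central series of $B$. Its terms are
normal in $H$. The next lemma unpacks the relators~\eqref{eq-rho} one at a time.

\begin{lemma}\label{lemma-unpack}
  The following hold for $0\leq\ell\leq k$:
  \begin{enumerate}[\rm (a)]
    \item $[B_i,B_j]\leq Z_\ell$ whenever $i\not\equiv j\pmod{p^{\ell+1}}$;
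    \item $Z_{\ell+1}$ contains $\rho_{\ell+1}$ and $r_1,\ldots,r_\ell$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We use induction on $\ell$. For $\ell=0$, part (a) is Lemma~\ref{lemma-top}.
  Since $\beta^\omega=\xi$,
  \[
    1=d(0,1)\,d(0,1)^\omega=\beta\alpha\beta^\omega\alpha^\omega
    =\beta\rho_1\alpha^\omega.
  \]
  So $\rho_1$ belongs to $C_0(1)$ as well as to $C_0(0)$. By (a), it commutes
  with every $B_i$, and therefore $\rho_1\in Z_1$.

  Suppose that $1\leq\ell\leq k$ and that the lemma holds for $\ell-1$. We work
  in $H/Z_\ell$, where $\rho_\ell=1$. By~\eqref{eq-rho}, this says that
  \begin{equation}\label{eq-level}
    \xi\cdot\eta_\ell=(\eta_\ell\bar r_\ell^{\,-1})\cdot(\rho_{\ell+1}^{-1}\xi).
  \end{equation}
  The elements $\xi$ and $\rho_{\ell+1}^{-1}\xi$ belong to $C_\ell(0)$, and
  $\eta_\ell$ and $\eta_\ell\bar r_\ell^{\,-1}$ belong to $C_\ell(p^\ell)$. By
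  Lemmas~\ref{lemma-disturbed} and~\ref{lemma-bc}, the subgroups
  \[
    \gen{c_\ell,c_\ell^{\,\xi}}\quad\text{and}\quad
    \gen{b_\ell,b_\ell^{\,\eta_\ell^{-1}}}
  \]
  commute. For every $s\in\Z$, the first contains
  $\xi^{-1}c_\ell^s\xi c_\ell^{-s}=\xi^{-1}\xi^{e^s}$ and the second contains
  $b_\ell^{-s}\eta_\ell b_\ell^s\eta_\ell^{-1}=\eta_\ell^{e^s}\eta_\ell^{-1}$.
  By~\eqref{eq-differences}, they therefore contain $B_0$ and $B_{p^\ell}$,
  respectively. So $B_0$ commutes with $B_{p^\ell}$ and, by
  Lemma~\ref{lemma-lambda}, with $B_{\lambda p^\ell}$. Every pair $(i,j)$ for
  which $j-i$ is $p^\ell$ times a unit is the image of $(0,p^\ell)$ or
  $(0,\lambda p^\ell)$ under an element of $T$. Together with the inductive
  hypothesis, this proves (a).

  In particular, $\xi$ and $\eta_\ell$ commute in $H/Z_\ell$, and
  so~\eqref{eq-rho} gives $\bar r_\ell=\rho_{\ell+1}^{-1}$ there. This element
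  lies in both $C_\ell(p^\ell)$ and $C_\ell(0)$, and so it is central in
  $B/Z_\ell$ by (a). Hence $Z_{\ell+1}$ contains $\rho_{\ell+1}$ and
  $\bar r_\ell$, and therefore $r_\ell$.
\end{proof}

\subsection{The proof of Theorem~\ref{theorem-H}}

By Lemma~\ref{lemma-unpack}, the group $B/Z_{k+1}$ is generated by $p^{k+1}$
pairwise commuting conjugates of the image of $C_k(0)$, and this image is a
quotient of $U$. Thus $B/Z_{k+1}$ is a quotient of a direct power of $U$, and in
particular it is finite.

Let $A$ be the image of $B_0$ in $B/[B,B]$, written additively. It is a finitely
generated abelian group on which $e$ acts, and $A=A(e-1)$
by~\eqref{eq-differences}. Since $e^p=1$, we obtain $A=A(e-1)^p\subseteq pA$, and
so $A$ is finite. The conjugates of $B_0$ under $\gen{a}$ generate $B$, and hence
$B/[B,B]$ is finite. Applying Lemma~\ref{lemma-schur} to
$B/Z_k,B/Z_{k-1},\ldots,B/Z_0$ in turn shows that $B$ is finite.

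Since $H/B$ is finite and metacyclic, and $Z_{k+1}$ is nilpotent, $H$ is finite
and $\cf(H)\subseteq\cf(U)=\cf(P)$. Lemma~\ref{lemma-H-onto} supplies the
required normal subgroup.\qed

\section{A presentation with $3$ relations}\label{section-Q}

In this section $N$, $m$, $\rho$, and $H$ are as in Theorem~\ref{theorem-H}. The
integer $D=m/2$ is even. We define the following words in two new letters $w$ and
$u$:
\[
  f=w^2,\qquad g=f^Du,\qquad b=g^N,\qquad a=g^{(N-1)^2},\qquad
  a_j=a^{w^j}\quad(j\in\Z).
\]

\begin{theorem}\label{theorem-Q}
  The group $Q$ with generators $w,u$ and relations
  \begin{enumerate}[label=\rm (Q\arabic*), ref=\rm Q\arabic*]
    \item\label{rel-Q1} $u^2=1$;
    \item\label{rel-Q2} $(bw^{1-D})^2=w^2$;
    \item\label{rel-Q3} $a_0a_1=a_1\,\rho(a_{-1},a_1)\cdot a_0^{-1}a_4$
  \end{enumerate}
  is finite, has a subgroup of index at most $2$ that maps onto $H$, and
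  satisfies $\cf(Q)\subseteq\cf(H)$.
\end{theorem}

The subgroup in question is $Q^+=\gen{f,u,u^w}$, which is normal and has index at
most $2$. Relation~\ref{rel-Q3} is a disturbed form of $a_0a_1=a_1a_0$ that
carries both~\ref{rel-H3} and~\ref{rel-H4}. We will use the fact that, in any
group where $b$ commutes with $f=w^2$,
\begin{equation}\label{eq-klein}
  (bw^{1-D})^2=b\,b^wf^{1-D}.
\end{equation}

\begin{lemma}\label{lemma-Q-onto}
  The group $Q^+$ maps onto $H$.
\end{lemma}
\begin{proof}
  Denote the generators of $H$ by $\hat a$ and $\hat f$. By~\ref{rel-H2},
  \ref{rel-H3}, and~\eqref{eq-minus-one}, the element $\iota=\hat f^D$ satisfies
  $\iota^2=1$ and inverts $\hat a$. In $H\wr C_2$, take $w=\sigma_{\hat f}$ and
  $u=(\iota\hat a,1)$. Then~\ref{rel-Q1} holds and, by~\eqref{eq-wreath},
  \[
    f=(\hat f,\hat f),\qquad g=(\hat a,\iota),\qquad b=(1,\iota),\qquad
    b^w=(\iota,1),\qquad a=(\hat a,1).
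  \]
  So~\ref{rel-Q2} holds by~\eqref{eq-klein}. Moreover $a_1=(1,\hat a)$ and
  $a_4=(\hat a^2,1)$, and $\rho(a_{-1},a_1)$ is a conjugate of
  $\rho(a_0,a_2)=(\rho(\hat a,\hat a^{\hat f}),1)=1$. Thus both sides
  of~\ref{rel-Q3} equal $(\hat a,\hat a)$. The resulting homomorphism maps $Q^+$
  into $H\times H$, and its first coordinate is onto.
\end{proof}

\subsection{Recovering the relations of $H$}

From now on we work in $Q$, and we write $c=b^w$.

\begin{lemma}\label{lemma-Q-basic}
  The following hold:
  \begin{enumerate}[\rm (a)]
    \item $b$ is central in $\gen{f,u}$, $bc=f^D$, and $w$ interchanges $b$
      and $c$;
    \item $a=cub^{N-1}$ and $a^N=b^{(N-1)^2}$;
    \item $\gen{c,c^a}=\gen{c,c^{a^{-1}}}=\gen{c,a}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By~\ref{rel-Q2}, $f$ commutes with $bw^{1-D}$, and hence with $b$. Since $b$
  commutes with $g=f^Du$, it commutes with $u$. Now~\ref{rel-Q2}
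  and~\eqref{eq-klein} give $bc=f^D$, and $c^w=b^f=b$. This proves (a).

  We have $g=bcu$, and so $a=g\cdot g^{N(N-2)}=cub^{N-1}$. The second equality in
  (b) is immediate from the definitions.

  Since $(cu)^N=g^Nb^{-N}=b^{1-N}$, part (b) gives $a=(cu)^{1-N}$. But
  $(cu)^2=cc^u=cc^a$ by~\ref{rel-Q1}, and $N$ is odd. So $a\in\gen{c,c^a}$, which
  means that $\gen{c,c^a}=\gen{c,a}$. Conjugating by $a^{-1}$ completes the proof
  of (c).
\end{proof}

\begin{lemma}\label{lemma-Q-commute}
  The subgroup $\gen{c,a_0}$ commutes with $\gen{b,a_{-1},a_1}$, and
  $a_0^{-2}a_4=\rho(a_{-1},a_1)^{-1}$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lemma-Q-basic}(a), $a_j$ commutes with $b$ if $j$ is even and
  with $c$ if $j$ is odd. So Lemma~\ref{lemma-disturbed} applies to~\ref{rel-Q3},
  and shows that $\gen{c,c^{a_0}}$ commutes with $\gen{b,b^{a_1^{-1}}}$. By
  Lemma~\ref{lemma-Q-basic}(c) and its conjugate under $w$, these subgroups are
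  $\gen{c,a_0}$ and $\gen{b,a_1}$. Conjugating by $w^{-1}$, we find that
  $\gen{c,a_0}$ also commutes with $\gen{b,a_{-1}}$. In particular, $a_0$
  commutes with $a_1$ and with $\rho(a_{-1},a_1)$, and~\ref{rel-Q3} reduces to
  the stated equality.
\end{proof}

\begin{lemma}\label{lemma-Q-relations}
  The subgroup $Z=\gen{b^2,c^2}$ is central in $Q^+$ and normal in $Q$. The
  images of $a$ and $f$ in $Q/Z$ satisfy~\ref{rel-H1}, \ref{rel-H2},
  \ref{rel-H3}, and~\ref{rel-H4}.
\end{lemma}
\begin{proof}
  Let $\varepsilon=a_0^{-2}a_4$, so that $a^{f^2}=a^2\varepsilon$. By
  Lemma~\ref{lemma-Q-commute}, $\varepsilon$ commutes with $a$ and $c$. By
  Lemma~\ref{lemma-Q-basic}(b) and~\ref{rel-Q1},
  \begin{equation}\label{eq-kappa}
    (c^{-1}a)^2=\kappa,\qquad\text{where }\kappa=b^{2N-2}
    \text{ is central in }\gen{f,u}.
  \end{equation}
  Equivalently, $ac^{-1}a=\kappa c$ and $c^{-1}ac^{-1}=\kappa a^{-1}$. Hence
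  \[
    (c^{-1}a^2)^2=c^{-1}a\cdot ac^{-1}a\cdot a
    =\kappa\cdot c^{-1}ac^{-1}\cdot c^2a=\kappa^2(c^2)^a.
  \]
  Conjugating~\eqref{eq-kappa} by $f^2$ gives
  $(c^{-1}a^2)^2\varepsilon^2=\kappa$, and so
  $(c^2)^a=\kappa^{-1}\varepsilon^{-2}$. The right side commutes with $a$, and
  therefore
  \begin{equation}\label{eq-c-squared}
    c^2=\kappa^{-1}\varepsilon^{-2}.
  \end{equation}
  Thus $c^2$ commutes with $a$, and hence with $u=c^{-1}ab^{1-N}$. It also
  commutes with $f$ and $u^w$, because $c$ does. So $c^2$ is central in $Q^+$,
  as is its conjugate $b^2$, and $Z$ is normal in $Q$.

  We now work modulo $Z$. Lemma~\ref{lemma-Q-basic} gives $a^N=1$ and
  $f^m=b^2c^2=1$. By~\eqref{eq-c-squared}, $\varepsilon^2=1$. On the other hand,
  $1=(a^N)^{f^2}=a^{2N}\varepsilon^N=\varepsilon^N$. Since $N$ is odd,
  $\varepsilon=1$, which is~\ref{rel-H3}. Finally, $\rho(a_{-1},a_1)=1$ by
  Lemma~\ref{lemma-Q-commute}, and conjugating by $w$ gives~\ref{rel-H4}.
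\end{proof}

\subsection{The proof of Theorem~\ref{theorem-Q}}

We first work in $Q/Z$. By Lemma~\ref{lemma-Q-relations}, $\gen{a,f}$ is a
quotient of $H$. By~\ref{rel-H1} and~\ref{rel-H3}, $E=\gen{a_0,a_2}$ is a normal
subgroup of $\gen{a,f}$ containing $a_j$ for every even $j$. So $E$ is finite and
$\cf(E)\subseteq\cf(H)$. By Lemma~\ref{lemma-Q-commute}, $a_0$ commutes with
$E^w=\gen{a_{-1},a_1}$. Since $f$ normalises $E^w$, it follows that $E$ and $E^w$
commute.

The element $b$ centralises $E$, and so $c=b^{-1}f^D$ normalises $E$. Hence
$EE^w$ is normalised by $w$, $b$, and $a$, and these three elements generate
$Q/Z$ by Lemma~\ref{lemma-Q-basic}(b). In the quotient by $EE^w$, the image of
the finite abelian group $\gen{b,c,f}$ has index at most $2$. Thus $Q/Z$ is
finite and $\cf(Q/Z)\subseteq\cf(H)$.

It follows that the centre of $Q^+$ has finite index. Consider the abelianisation
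of $Q^+$ modulo its torsion subgroup. There $u$ and $u^w$ are trivial, so that
$b=c=f^{DN}$, and $bc=f^D$ becomes $f^{D(2N-1)}=1$. Hence $Q^+$ has finite
abelianisation, and it is finite by Lemma~\ref{lemma-schur}. So $Q$ is finite,
and $\cf(Q)\subseteq\cf(H)$ because $Z$ is abelian. The remaining assertion is
Lemma~\ref{lemma-Q-onto}.\qed

\section{A presentation with $2$ relations}\label{section-G}

The last reduction applies to any finite group with a presentation of a certain
shape, and we state it in that generality.

\begin{theorem}\label{theorem-G}
  Write $f=w^2$ and $f_j=f^{uw^j}$ for $j\in\Z$. Let $Y$ be a word in two letters
  and let $R$ be a word in $f$ and the $f_j$. Suppose that the exponent sums of
  $Y$ and $R$ in their respective letters are positive, and that the group $Q$
  with generators $w,u$ and relations
  \begin{enumerate}[label=\rm (Q\arabic*), ref=\rm Q\arabic*, start=4]
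    \item[\rm (\ref{rel-Q1})] $u^2=1$;
    \item\label{rel-Q4} $(u\,Y(f,f^u)\,w)^2=w^2$;
    \item\label{rel-Q5} $R=1$
  \end{enumerate}
  is finite. Define the following words in $x$ and $y$:
  \[
    v=x^2,\qquad b=y^2,\qquad c=b^x,\qquad y_j=y^{x^j},\qquad
    d_j=(c^y)^{x^j}\quad(j\in\Z).
  \]
  Let $R'$ be obtained from $R$ by substituting $b$ for $f$ and $d_{2j+1}$ for
  $f_j$. Then the group $G$ with generators $x,y$ and relations
  \begin{enumerate}[label=\rm (G\arabic*), ref=\rm G\arabic*]
    \item\label{rel-G1} $y^2x^{-1}y^2=x^3$;
    \item\label{rel-G2} $y_0y_1=Y(d_{-1},b)\,R'\cdot Y(c,d_0)\,v$
  \end{enumerate}
  is finite, has a subgroup of index at most $2$ that maps onto $Q$, and
  satisfies $\cf(G)\subseteq\cf(Q)$.
\end{theorem}

Here the subgroup is $G^+=\gen{v,y_0,y_1}$, which is normal and has index at most
$2$. We abbreviate $Y(f,f^u)$ to $\bar Y$. Note that if $u^2=1$, then
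\begin{equation}\label{eq-Y}
  Y(f_{-1},f)=w\,Y(f^u,f)\,w^{-1}=wu\bar Yuw^{-1}.
\end{equation}
Relation~\ref{rel-G1} can be written as $(x^{-1}b)^2=v$. It implies that $v$
commutes with $x^{-1}b$, and hence with $b$. Conversely, when $v$ commutes with
$b$ we have $(x^{-1}b)^2=cbv^{-1}$. So~\ref{rel-G1} is equivalent to the pair of
relations
\begin{equation}\label{eq-G1}
  vb=bv,\qquad cb=v^2.
\end{equation}

\begin{lemma}\label{lemma-G-onto}
  The group $G^+$ maps onto $Q$.
\end{lemma}
\begin{proof}
  In $Q\wr C_2$, take $x=\sigma_w$ and $y=(u,wu\bar Y)$. The element $wu\bar Y$
  is the conjugate of $u\bar Yw$ by $w^{-1}$, and so its square is $f$
  by~\ref{rel-Q4}. Using~\eqref{eq-wreath}, we obtain
  \[
    v=(w,w),\quad b=(1,f),\quad c=(f,1),\quad y_1=(u\bar Yw,u),\quad
    d_{2j}=(f_j,1),\quad d_{2j+1}=(1,f_j).
  \]
  So~\eqref{eq-G1} holds, and $R'=(1,R)=1$. By~\eqref{eq-Y}, both sides
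  of~\ref{rel-G2} equal $(\bar Yw,wu\bar Yu)$. The resulting homomorphism maps
  $G^+$ into $Q\times Q$, and its first coordinate is onto.
\end{proof}

\subsection{Recovering the relations of $Q$}

From now on we work in $G$. By~\eqref{eq-G1}, the elements $b$, $c$, and $v$
commute with each other, and $x$ interchanges $b$ and $c$. Therefore
\begin{equation}\label{eq-parity}
  y_j^2=b\text{ and }d_j=c^{y_j}\text{ if $j$ is even},\qquad
  y_j^2=c\text{ and }d_j=b^{y_j}\text{ if $j$ is odd}.
\end{equation}
We set
\[
  L_0=\gen{c,d_j\mid j\text{ even}},\qquad L_1=\gen{b,d_j\mid j\text{ odd}}.
\]
These subgroups are interchanged by $x$ and normalised by $v$.
By~\eqref{eq-parity}, $b$ centralises $L_0$ and $c$ centralises $L_1$.

\begin{lemma}\label{lemma-G-normal}
  The subgroups $L_0$ and $L_1$ commute, and both are normal in $G^+$.
\end{lemma}
\begin{proof}
  The elements $y_0$ and $Y(c,d_0)v$ commute with $b$, and the elements $y_1$ and
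  $Y(d_{-1},b)R'$ commute with $c$. Applying Lemma~\ref{lemma-disturbed}
  to~\ref{rel-G2}, we find that $d_0=c^{y_0}$ commutes with $b^{y_1^{-1}}$. The
  latter element is $d_1$, since $y_1^2=c$ commutes with $b$. Conjugating by
  $x^{-1}$ shows that $d_0$ also commutes with $d_{-1}$. For odd $j$ we have
  $d_{j+4}=d_j^{\,cb}=d_j^{\,b}$, and so $L_1=\gen{b,d_{-1},d_1}$. Hence $d_0$
  centralises $L_1$. So do its conjugates under $\gen{v}$, and so does $c$. Thus
  $L_0$ and $L_1$ commute.

  It follows that $J=L_0L_1\gen{v}$ is a subgroup in which $L_0$ and $L_1$ are
  normal, and that $x$ normalises $J$. By~\ref{rel-G2},
  $y_0^{-1}y_1=b^{-1}y_0y_1\in J$. Conjugating by powers of $x$, we see that all
  of the cosets $y_jJ$ are equal. Let $i\in\Z$. If $j$ is even, then
  $d_j^{\,y_j}=c^b=c$, and so $d_j^{\,y_i}$ is a conjugate of $c$ under $J$. The
  same is true of $c^{y_i}$, because $c^{y_1}=c$. Hence $L_0^{y_i}\leq L_0$, and
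  equality holds because $y_i^2\in J$. So $L_0$ is normal in $G^+$, and therefore
  so is $L_1=L_0^x$.
\end{proof}

\begin{lemma}\label{lemma-G-relations}
  The groups $G^+/L_0$ and $G^+/L_1$ are quotients of $Q$.
\end{lemma}
\begin{proof}
  The two groups are isomorphic, and so we consider $G^+/L_1$. Denote the images
  of $y_0$ and $v$ by $u$ and $w$. Since $b$ is trivial in this quotient,
  \ref{rel-Q1} holds, $c=w^2=f$, and $d_{2j}=f_j$.

  Relation~\ref{rel-G2} becomes $y_1=u\bar Yw$. Hence $u$ and $w$ generate the
  quotient, and $y_1^2=c$ is~\ref{rel-Q4}. The conjugate of~\ref{rel-G2} by
  $x^{-1}$ becomes
  \[
    y_{-1}u=Y(f_{-1},f)\,R\,w.
  \]
  Here $y_{-1}=wy_1w^{-1}=wu\bar Y$. By~\eqref{eq-Y}, the displayed equality says
  that $R=1$, which is~\ref{rel-Q5}.
\end{proof}

\subsection{The proof of Theorem~\ref{theorem-G}}

Let $L=L_0L_1$. By Lemmas~\ref{lemma-G-normal} and~\ref{lemma-G-relations}, the
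subgroup $L_0\cap L_1$ is central in $L$ and has finite index in $G^+$. Choose
$M\geq1$ such that $b^M,c^M\in L_0\cap L_1$. Then $c^M$ commutes with $L$, $v$,
and $y_1$, and these generate $G^+$ by~\ref{rel-G2}. So $c^M$ is central in
$G^+$, as is its conjugate $b^M$.

Let $Z=\gen{b^M,c^M}$. The group $L/Z$ is generated by finitely many conjugates
of $b$ and $c$, which have finite order modulo $Z$, and its centre has finite
index. By Lemma~\ref{lemma-schur} it is finite. Hence the central subgroup $Z$
has finite index in $G^+$.

Next we consider the abelianisation of $G^+$ modulo its torsion subgroup, written
additively. There $b=2y_0$, $c=2y_1$, and $2v=b+c$, so that $v=y_0+y_1$.
By~\eqref{eq-parity}, $d_j$ equals $c$ for even $j$ and $b$ for odd $j$. Let
$\kappa$ and $\mu$ be the exponent sums of $Y$ and $R$. Then~\ref{rel-G2} and its
conjugate under $x$ give
\[
  (\kappa+\mu)b+\kappa c=0,\qquad \kappa b+(\kappa+\mu)c=0.
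\]
The determinant $\mu(2\kappa+\mu)$ is positive, and so $b=c=0$. It follows that
$y_0=y_1=v=0$, and so $G^+$ has finite abelianisation. By
Lemma~\ref{lemma-schur}, $G^+$ is finite, and hence so is $G$.

Finally, $L_0\cap L_1$ is abelian, and so
$\cf(G)=\cf(G^+/L_0)\cup\cf(G^+/L_1)\subseteq\cf(Q)$. The remaining assertion is
Lemma~\ref{lemma-G-onto}.\qed

\subsection{The proof of Theorem~\ref{theorem-main}}\label{subsection-main}

Let $K$ be a finite group. Lemma~\ref{lemma-involutions},
Theorem~\ref{theorem-H}, and Theorem~\ref{theorem-Q} provide finite groups $P$,
$H$, and $Q$ in turn. We check that the presentation of $Q$ has the shape
required in Theorem~\ref{theorem-G}, using the notation of
Section~\ref{section-Q}.

In the presence of~\ref{rel-Q1}, we have $g=u(f^u)^D$ and $g^2=f^D(f^u)^D$. Hence
$bw^{1-D}=u\,Y(f,f^u)\,w$, where
\[
  Y(X_1,X_2)=X_2^D\,(X_1^DX_2^D)^{(N-1)/2}\,X_1^{-D/2}.
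\]
So~\ref{rel-Q2} is equivalent to~\ref{rel-Q4}, and the exponent sum $DN-D/2$ of
$Y$ is positive. Similarly, $a_j=(f^Df_j^D)^{(N-1)^2/2}$. Substituting these words
into
\[
  R=a_1^{-1}a_0^{-1}a_1\,\rho(a_{-1},a_1)\,a_0^{-1}a_4
\]
puts~\ref{rel-Q3} in the form~\ref{rel-Q5}. If $s\geq2$ is the exponent sum of
$\rho$, then that of $R$ is $D(N-1)^2(s-1)$, which is positive.

Theorem~\ref{theorem-G} now gives a finite group $G$ with a presentation of the
form stated in Theorem~\ref{theorem-main}, and this proves (a). Each group in the
list $G,Q,H,P,K$ has a normal subgroup that maps onto the next group in the list.
Taking preimages proves (b), and it follows that $\cf(K)\subseteq\cf(G)$. Since
\[
  \cf(G)\subseteq\cf(Q)\subseteq\cf(H)\subseteq\cf(P)=\cf(K),
\]
part (c) holds too.\qed

\section*{Glossary of relations}

The labelled relations are collected here. The abbreviations in them are defined
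in the sections indicated.

\begin{center}
  \renewcommand{\arraystretch}{1.25}
  \begin{tabular}{lll}
    (\ref{rel-H1}) & $a^N=1$ & Section~\ref{section-H}\\
    (\ref{rel-H2}) & $f^m=1$ & \\
    (\ref{rel-H3}) & $a^{f^2}=a^2$ & \\
    (\ref{rel-H4}) & $\rho(a,a^f)=1$ & \\
    (\ref{rel-Q1}) & $u^2=1$ & Section~\ref{section-Q}\\
    (\ref{rel-Q2}) & $(bw^{1-D})^2=w^2$ & \\
    (\ref{rel-Q3}) & $a_0a_1=a_1\,\rho(a_{-1},a_1)\cdot a_0^{-1}a_4$ & \\
    (\ref{rel-Q4}) & $(u\,Y(f,f^u)\,w)^2=w^2$ & Section~\ref{section-G}\\
    (\ref{rel-Q5}) & $R=1$ & \\
    (\ref{rel-G1}) & $y^2x^{-1}y^2=x^3$ & \\
    (\ref{rel-G2}) & $y_0y_1=Y(d_{-1},b)\,R'\cdot Y(c,d_0)\,v$ &
  \end{tabular}
\end{center}

\end{document}
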